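\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\HH{\mathbb{H}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\OO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\tM{\widetilde{M}}
\def\hG{\widehat{\Gamma}}
\def\one{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\re}{Re}

\title{On commensurability and ortho spectrum rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify hyperbolic manifolds by their ortho spectrum. In every dimension, two finite volume hyperbolic manifolds with non empty compact totally geodesic boundary have the same ortho spectrum if and only if they cover a common orbifold with the same degree. In particular the ortho spectrum determines the commensurability class. As a corollary, it determines the systolic length of a surface up to a factor of $12|\chi|$.
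\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Vign\'eras \cite{Vig} and Sunada \cite{Sun} constructed closed hyperbolic surfaces which have the same length spectrum without being isometric. Their pairs are \textit{commensurable}: they have a common finite cover. Whether this is forced by the spectrum is a central question of the subject, see \cite{Reid}.

A hyperbolic manifold $M$ with totally geodesic boundary has a second spectrum, introduced by Basmajian \cite{Bas}. The \textit{ortho spectrum} $\OO(M)$ lists, with multiplicity, the lengths of the geodesic arcs perpendicular to $\partial M$ at both ends. For compact $M$ it determines
\begin{itemize}
\item the volume of $\partial M$, by Basmajian's identity \cite{Bas};
\item the volume of $M$, by the identities of Bridgeman \cite{Bri}, Bridgeman--Kahn \cite{BK} and Calegari \cite{Cal}.
\end{itemize}

Masai and McShane \cite{MM} asked how much of the geometry it determines. They observed that finite covers of the same degree of a given surface have the same ortho spectrum, and used cyclic covers to show that the systolic length is not determined. On the positive side, they proved that one holed tori are distinguished from one another, and that only finitely many structures on a compact surface with one boundary component share an ortho spectrum. In dimension $3$ they recovered the Hausdorff dimension of the limit set. Le Quellec \cite{LQ} extended the finiteness theorem to any number of boundary components and proved that a generic structure is determined.

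These results leave open the basic question: \textit{is there any source of isospectral pairs other than covers?} The identities do not decide this. Indeed, the ratio of the two volumes takes the same value on infinitely many commensurability classes \cite{DV}.

\subsection{Statement of results}
We show that there is no other source, in any dimension. Fix $n\geq 2$. By a \textit{bordered manifold} we mean a complete connected hyperbolic $n$-manifold of finite volume whose boundary is non empty, compact and totally geodesic. It may have cusps and need not be orientable. Our orbifolds may have mirrors.

\begin{thm}\label{main}
For bordered manifolds $M$ and $M'$ the following are equivalent.
\begin{enumerate}
\item $\OO(M)=\OO(M')$.
\item $M$ and $M'$ have isometric universal covers and the same volume.
\item $M$ and $M'$ are covers, of the same finite degree, of one hyperbolic orbifold with totally geodesic boundary.
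\end{enumerate}
In particular, bordered manifolds with the same ortho spectrum are commensurable.
\end{thm}

So the ortho spectrum determines the limit set itself, up to a M\"obius transformation. If we regard $\OO(M)$ as the function assigning to each length its multiplicity, then a stronger statement holds.

\begin{thm}\label{independent}
The ortho spectra of pairwise incommensurable bordered manifolds are linearly independent over $\RR$.
\end{thm}

Write $M=\tM/\Gamma$, let $\hG$ be the full isometry group of the universal cover $\tM$, and put $d(M)=[\hG:\Gamma]$. This index is finite (Lemma \ref{covers}). We can now list all the manifolds with a given ortho spectrum.

\begin{cor}\label{list}
The isometry classes of bordered manifolds $M'$ with $\OO(M')=\OO(M)$ correspond bijectively to the conjugacy classes of torsion free subgroups of index $d(M)$ in $\hG$. There are finitely many, and each satisfies
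$$\sys(M')\leq d(M)\,\sys(M),$$
where $\sys$ is the length of the shortest closed geodesic. If $M$ is a surface then $d(M)\leq 12|\chi(M)|$.
\end{cor}

The cyclic covers of \cite[Section 6]{MM} show that the ratio of the systoles can grow linearly in $|\chi|$, so the order of this bound is correct.

The proof of Theorem \ref{main} has three steps. Attach funnels to $M$ and integrate the Green's function, with spectral parameter $z$, over $\partial M\times\partial M$. The result is a function of $z$ which depends only on $\OO(M)$. Replacing $z$ by $-z$ does not change the equation inside $M$, but it changes the boundary condition imposed by the funnels, by a factor which is \textit{periodic} in $z$. A uniqueness theorem for holomorphic functions lets us freeze this factor, and then repeat the operation. In this way the ortho spectrum determines the same integral for an infinite dimensional family of boundary conditions (Section \ref{sec.green}).

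Varying the boundary condition produces sums over chains of ortho geodesics, joined by segments in the boundary. From these sums we read off the relative position of any four consecutive boundary hyperplanes along suitable chains (Section \ref{sec.moments}). Finally, chains which keep returning to the same two hyperplanes determine the universal cover (Section \ref{sec.rigidity}).

\subsection{Questions, remarks, further work}
Several of our tools are well known. The computation in the funnel is classical in scattering theory \cite{GZ}, Dirichlet-to-Neumann maps are studied together with funnels in \cite{GG}, and the truncation in the cusps is that of Lax and Phillips \cite{LP}. Uniqueness from values on an arithmetic progression is familiar from the complex angular momentum method in inverse scattering \cite{Ramm,DN}. Chaubet \cite{Cha} proved the meromorphic continuation of the Poincar\'e series of the ortho spectrum of a negatively curved surface. Battista and Souto \cite{BS} recover multi-step ortho spectra from richer data, namely the times at which a random geodesic crosses a multicurve.

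Our argument needs funnels, so it says nothing about closed manifolds. It also needs the boundary to be compact, so the problem for ideal polygons mentioned in \cite{MM} is not covered. Masai and McShane suggested that the length spectrum might determine the ortho spectrum. By Theorem \ref{main}, for surfaces of the same area this is equivalent to the commensurability of bordered surfaces with the same length spectrum.

\section{Ortho geodesics}

\subsection{Walls}
We use the hyperboloid model $\HH^n\subset\RR^{n,1}$. The universal cover $\tM$ is a convex subset of $\HH^n$ bounded by a locally finite family of hyperplanes, which we call \textit{walls}. Let $V$ be the set of their outward unit normals, and $H_v$ the wall with normal $v$. Thus
$$\tM=\{y\in\HH^n:\ip yv\leq0\text{ for all }v\in V\},\qquad V\subset\mathcal Q:=\{x:\ip xx=1\}.$$
Since $\partial M$ is compact, $\Gamma$ has finitely many orbits on $V$, the stabiliser $\Gamma_v$ acts cocompactly on $H_v$, and the distances $\ell(v,w)$ between distinct walls are bounded below by some $\ell_{\min}>0$. For $v\neq w$ we have $\ip vw=-\cosh\ell(v,w)$. In particular,
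\begin{equation}\label{closing}
\text{for } v,w\in V,\qquad \ip vw=1\iff v=w.
\end{equation}
The common perpendicular of $H_v$ and $H_w$ lies in $\tM$ and meets $H_v$ at the \textit{foot}
\begin{equation}\label{foot}
p(v,w)=\frac{w+\cosh\ell(v,w)\,v}{\sinh\ell(v,w)}.
\end{equation}
Distinct walls have distinct feet on $H_v$, since $H_w$ is the wall through which the perpendicular at $p(v,w)$ leaves $\tM$.

As $\Gamma$ is torsion free, it acts freely on ordered pairs of distinct walls and never interchanges the members of a pair. The orbits are the oriented ortho geodesics of $M$.

\begin{lem}\label{dense}
The set $V$ is Zariski dense in the irreducible real quadric $\mathcal Q$. The set $\tM$ contains no half-space.
\end{lem}
\begin{proof}
The quadric is a connected real analytic manifold, so it is irreducible. There are at least two walls, since $M$ has finite volume, and the limit set contains their ideal boundaries. Hence no finite index subgroup of $\Gamma$ fixes a point at infinity or preserves a proper totally geodesic subspace. A subgroup of $SO_0(n,1)$ with these two properties is discrete or dense \cite[Section 4.4]{CG}. The Zariski closure of $\Gamma$ is closed and not discrete, so it contains $SO_0(n,1)$, which is transitive on $\mathcal Q$.

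The limit set is not the whole sphere, so it is nowhere dense. Every half-space therefore contains a smaller one which embeds in $\HH^n/\Gamma$. This cannot lie in $\tM$, because $M$ has finite volume.
\end{proof}

\subsection{Covers and the perimeter}

\begin{lem}\label{covers}
The group $\hG$ is discrete and $d(M)$ is finite. The function $\OO(M)/\Vol(M)$ depends only on the isometry class of $\tM$.
\end{lem}
\begin{proof}
The group $\hG$ permutes the discrete set $V$, which spans $\RR^{n,1}$. So it is discrete, and $d(M)=\Vol(M)/\Vol(\tM/\hG)$. The number of oriented ortho geodesics of length $\ell$ in $M$ is
$$d(M)\sum_{(v,w)}|\mathrm{Stab}_{\hG}(v,w)|^{-1},$$
where the sum is over the $\hG$-orbits of ordered pairs of walls at distance $\ell$.
\end{proof}

\begin{thm}[Basmajian \cite{Bas}]\label{basmajian}
Let $B(r)$ be the volume of a ball of radius $r$ in $\HH^{n-1}$. Then
$$\Vol(\partial M)=2\sum_{\ell\in\OO(M)}B(\log\coth(\ell/2)).$$
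\end{thm}

The proof only requires the limit set to have measure zero. This holds for all bordered manifolds, since $\Gamma$ is geometrically finite and not a lattice.

\section{Geometry of chains}\label{sec.chains}

A \textit{chain} is a sequence $c=(v_0,\dots,v_{k+1})$ in $V$, with $k\geq1$ and $v_j\neq v_{j+1}$. Write $H_j=H_{v_j}$ and
$$\ell_j=\ell(v_j,v_{j+1})\quad(0\leq j\leq k),\qquad L(c)=\ell_0+\dots+\ell_k.$$
The $j$th perpendicular runs from $p_j^+=p(v_j,v_{j+1})$ to $p_{j+1}^-=p(v_{j+1},v_j)$. The \textit{steps} of $c$ are the distances $d_i=d(p_i^-,p_i^+)$, for $1\leq i\leq k$. By \eqref{foot},
\begin{equation}\label{hexagon}
-\ip{v_{i-1}}{v_{i+1}}=\sinh\ell_{i-1}\sinh\ell_i\cosh d_i-\cosh\ell_{i-1}\cosh\ell_i,
\end{equation}
and $d_i>0$ exactly when $v_{i-1}\neq v_{i+1}$.

\begin{lem}\label{finite}
There are finitely many $\Gamma$-orbits of chains with given $k$, bounded $L(c)$ and bounded steps. There are finitely many $\Gamma$-orbits of tuples $(u,w_1,\dots,w_m)$ in $V$, with $w_j\neq u$, for which the numbers $\ip u{w_j}$ and $\ip{w_j}{w_{j+1}}$ are prescribed.
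\end{lem}
\begin{proof}
In both cases all the walls meet a ball of bounded radius centred on $\partial\tM$; in the second case this follows from \eqref{hexagon}. Now use compactness of $\partial M$ and local finiteness.
\end{proof}

Suppose that all the steps are positive. Let $a_i^\pm$ be the unit tangent vector at $p_i^\pm$ pointing towards $p_i^\mp$. The tangent spaces to $H_i$ at $p_i^+$ and to $H_{i+1}$ at $p_{i+1}^-$ are both equal to the Euclidean space $E_i=\mathrm{span}(v_i,v_{i+1})^\perp$. So we may define angles by
$$\cos\theta_i=\ip{a_i^+}{a_{i+1}^-}\qquad(1\leq i\leq k-1).$$

\begin{lem}\label{window}
The Gram matrix of $v_{i-1},v_i,v_{i+1},v_{i+2}$ is determined by $\ell_{i-1},\ell_i,\ell_{i+1},d_i,d_{i+1}$ and $\cos\theta_i$. The components of $v_{i-1}$ and $v_{i+2}$ in $E_i$ are positive multiples of $a_i^+$ and $a_{i+1}^-$ respectively.
\end{lem}
\begin{proof}
By \eqref{foot},
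\begin{align*}
v_{i-1}&=\sinh\ell_{i-1}\,(\cosh d_i\,p_i^++\sinh d_i\,a_i^+)-\cosh\ell_{i-1}\,v_i,\\
v_{i+2}&=\sinh\ell_{i+1}\,(\cosh d_{i+1}\,p_{i+1}^-+\sinh d_{i+1}\,a_{i+1}^-)-\cosh\ell_{i+1}\,v_{i+1}.
\end{align*}
The points $p_i^+$ and $p_{i+1}^-$ are combinations of $v_i,v_{i+1}$ with coefficients depending only on $\ell_i$. Both claims follow.
\end{proof}

Let $\Xi(c)$ be the symmetric tridiagonal $k\times k$ matrix with
$$\Xi_{ii}=\coth\ell_{i-1}+\coth\ell_i,\qquad \Xi_{i,i+1}=\frac{\cos\theta_i}{\sinh\ell_i}.$$
It arises as follows. For any chain consider the manifold
$$Y_c=\prod_{j=0}^kH_j\times H_{j+1},$$
with points $(x_j^+,x_{j+1}^-)_{j}$, and the functions
$$\delta_j=d(x_j^+,x_{j+1}^-),\qquad S=\delta_0+\dots+\delta_k,\qquad s_i=d(x_i^-,x_i^+).$$

\begin{lem}\label{gauss}
The function $S$ is proper, and its only critical point is the non degenerate minimum $x_j^\pm=p_j^\pm$, with value $L(c)$. Let $q_c$ be the quadratic term of its Taylor expansion there. If the steps are positive, let $\xi_i$ be the differential of $s_i$ at the minimum. Then, for the Gaussian probability measure proportional to $e^{-q_c}$, the vector $(\xi_1,\dots,\xi_k)$ has covariance matrix $\Xi(c)$.
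\end{lem}
\begin{proof}
Let $\eta,\eta'\in E_j$ be the normal coordinates of $x_j^+,x_{j+1}^-$. Then
$$\cosh\delta_j=\cosh\ell_j\cosh|\eta|\cosh|\eta'|-\frac{\sinh|\eta|\sinh|\eta'|}{|\eta||\eta'|}\ip\eta{\eta'},$$
so $\delta_j$ is proper. A critical point is a common perpendicular, so it is unique. The quadratic term is
$$\frac{\cosh\ell_j\,(|\eta|^2+|\eta'|^2)-2\ip\eta{\eta'}}{2\sinh\ell_j}.$$
Inverting the Hessian, $\eta$ and $\eta'$ each have covariance $(\coth\ell_j)I$, and their mutual covariance is $(\sinh\ell_j)^{-1}I$. Different values of $j$ give independent pairs. If $\eta_i^\pm$ is the coordinate of $x_i^\pm$, then $\xi_i=-\ip{\eta_i^-}{a_i^-}-\ip{\eta_i^+}{a_i^+}$, and the result follows.
\end{proof}

\begin{defn}
Two chains $c,c'$ with $k$ positive steps, possibly in different manifolds, \textit{match} if $L(c)=L(c')$ and there is a permutation $\pi$ such that
$$d_{\pi(i)}(c')=d_i(c),\qquad \Xi(c')_{\pi(i)\pi(j)}=\Xi(c)_{ij}\qquad\text{for all }i,j.$$
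A chain is \textit{good} if $k\geq2$, its steps are positive, no $\cos\theta_i$ vanishes, and the lengths $\ell_j$ with $j$ even form the same multiset as those with $j$ odd.
\end{defn}

\begin{lem}\label{decode}
If $c$ is good and $c'$ matches $c$ then, after possibly reversing $c'$, we have $\ip{v_i'}{v_j'}=\ip{v_i}{v_j}$ whenever $|i-j|\leq3$.
\end{lem}
\begin{proof}
Since $\Xi(c)_{i,i+1}\neq0$ and $\Xi(c')$ is tridiagonal, $|\pi(i+1)-\pi(i)|=1$ for all $i$. So $\pi$ is monotone, and after reversing $c'$ if necessary it is the identity. Comparing diagonal entries, there is a real $t$ such that
$$\coth\ell_j'=\coth\ell_j+(-1)^jt\qquad\text{for all }j.$$
Pair each even index with an odd index of the same length in $c$. The inverse of $\coth$ is strictly convex on $(1,\infty)$, so $t\neq0$ would give $L(c')>L(c)$. Thus $\ell_j'=\ell_j$. The remaining entries give $\cos\theta_i'=\cos\theta_i$, and Lemma \ref{window} applies.
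\end{proof}

\section{The Green's function on the boundary}\label{sec.green}

In this section and the next, $M$ and $M'$ are finite disjoint unions of bordered manifolds with $\OO(M)=\OO(M')$. A chain of $M$ is a chain in the universal cover of one of its components. All Laplacians are non negative, and we put
$$\rho=\frac{n-1}2,\qquad\mu_*=\frac{(n-2)^2}4,\qquad R=n+1.$$

\subsection{Dirichlet-to-Neumann maps}
Let $\Sigma=\partial M$ and let $A$ be its Laplacian. Let $X$ be the complete manifold obtained by attaching to $M$ the funnels $\Sigma\times[0,\infty)$, with metric $dr^2+\cosh^2r\,g_\Sigma$. Choose disjoint neighbourhoods $T_j\times[0,\infty)$, $1\leq j\leq h$, of the cusps of $M$, with metrics $dr^2+e^{-2r}g_j$ and disjoint from $\Sigma$. For compact $M$ one simply takes $h=0$. Put
$$\cH=L^2(\Sigma)\oplus\CC^h,\qquad\cH^{\pm}=H^{\pm1/2}(\Sigma)\oplus\CC^h,$$
and let $\one\in L^2(\Sigma)$ be the constant function $1$. We extend $A$ to $\cH$ by the scalar $\mu_*-\frac14$ on $\CC^h$.

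Let $\cS$ be the discrete set of numbers which are eigenvalues of $A$ for $M$ or for $M'$. A function $b$ on $\cS$ is called a \textit{multiplier}. It defines an operator $b(A)$ for each of the two manifolds, which we also denote by $b$.

The trace $\tau:H^1(X)\to\cH^+$ sends $u$ to its restriction to $\Sigma$ together with the numbers $\Vol(T_j)^{-1/2}\int_{T_j\times\{0\}}u$. For $\re z>\rho$ define
$$G_z=\tau\,(\Delta_X-\rho^2+z^2)^{-1}\tau^*:\cH^-\to\cH^+.$$
We compute $G_z$ by solving the equation $(\Delta_X-\rho^2+z^2)u=0$ separately outside and inside $M$.

\textit{Outside.} For $\mu\in\cS$ put $\omega=\sqrt{\mu-\mu_*}$; the choice of root will not matter. Let $\varphi$ be an eigenfunction on $\Sigma$ with eigenvalue $\mu$. Then $(\cosh r)^{-\rho}w(r)\varphi$ is a solution in the funnel exactly when
$$w''=\Big(z^2+\frac{\omega^2+1/4}{\cosh^2r}\Big)w.$$
The decaying solution is the Ferrers function $\mathsf P^{-z}_{-1/2+i\omega}(\tanh r)$. By \cite[14.5.1--2]{DLMF}, the ratio $-w'(0)/w(0)$ equals
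\begin{equation}\label{D}
D_z(\mu)=2\prod_\pm\frac{\Gamma(\frac z2+\frac34\pm\frac{i\omega}2)}{\Gamma(\frac z2+\frac14\pm\frac{i\omega}2)}.
\end{equation}
Note that $D_z(\mu_*-\frac14)=z$. By Stirling's formula, $D_z(\mu)=\sqrt\mu+O(1)$ as $\mu\to\infty$, locally uniformly in $z$. For $\re z\geq R$ it has no zeros or poles and is $O(|z|+\sqrt{|\mu|})$.

Define multipliers
$$C(\mu)=\cosh\pi\omega,\qquad\beta_t=\frac{C-t}{C+t}\qquad(t\in\CC,\ -t\notin C(\cS)).$$
The reflection formula for the Gamma function gives
$$\frac{D_{-z}}{D_z}=\prod_\pm\cot\pi\Big(\frac z2+\frac14\pm\frac{i\omega}2\Big),$$
that is,
\begin{equation}\label{reflection}
D_{-z}=\beta_{\sin\pi z}\,D_z.
\end{equation}

\textit{Inside.} From each $u\in H^1(M)$ subtract, in the cusp neighbourhoods, its average over each cross section. Let $\mathcal W$ be the resulting space, with the piecewise $H^1$ norm. It embeds compactly in $L^2$, because the first non zero eigenvalue of the cross section at height $r$ grows like $e^{2r}$. Taking traces from the compact side defines a surjection $\tau:\mathcal W\to\cH^+$. On $\mathcal W$ consider the form
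$$a_z(u,v)=\int_M\nabla u\cdot\nabla\bar v+(z^2-\rho^2)u\bar v.$$
For $z$ outside a discrete set, each $f\in\cH^+$ has a unique extension $u_f\in\mathcal W$ such that $a_z(u_f,\cdot)$ vanishes on $\ker\tau$. Define $N_z:\cH^+\to\cH^-$ by
$$\ip{N_zf}{\tau v}=a_z(u_f,v)-\rho\ip f{\tau v}_{\CC^h}.$$
This family is holomorphic and $N_{-z}=N_z$. The differences $N_z-N_{z'}$ are compact, since $a_z-a_{z'}$ is a multiple of the $L^2$ pairing.

\begin{lem}\label{continuation}
For $\re z\geq R$ we have $G_z=(N_z+D_z)^{-1}$, and the norm of $G_z$ on $\cH$ is $O(|z|^2)$. There is a closed countable set $Z=-Z$ such that $G_z$ continues holomorphically to $\CC\setminus Z$, where it satisfies
\begin{equation}\label{resolvent}
G_z-G_{-z}=G_z(D_{-z}-D_z)G_{-z}.
\end{equation}
\end{lem}
\begin{proof}
Split the weak form of the equation $(\Delta_X-\rho^2+z^2)u=\tau^*f$ into the contributions of $\mathcal W$, the funnels and the cusp averages. The funnels contribute $D_z$. A cusp average is a multiple of $e^{(\rho-z)r}$ and contributes $z-\rho$; the term $-\rho$ has been included in $N_z$. So the equation for $\tau u$ is $(N_z+D_z)\tau u=f$. Conversely, a solution of this equation extends to a solution on $X$. This proves the formula.

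For $x\geq0$ we have $|x-\rho^2+z^2|\geq(R-\rho)^2\geq1$, and hence $(1+x)/|x-\rho^2+z^2|=O(|z|^2)$. By the spectral theorem this bounds the resolvent as a map $H^{-1}(X)\to H^1(X)$, and so it bounds $G_z$.

Away from a discrete set, $N_z+D_z$ is a holomorphic family of compact perturbations of the invertible operator $N_R+D_R:\cH^+\to\cH^-$. The analytic Fredholm theorem gives the continuation. Equation \eqref{resolvent} follows from $N_{-z}=N_z$.
\end{proof}

We enlarge $Z$ so that it works for both manifolds, and so that $\beta_{\sin\pi z}$ is defined for $z\notin Z$. The set $\CC\setminus Z$ is connected.

\subsection{What the ortho spectrum gives directly}
Let $g_z(\delta)$ be the kernel of $(\Delta-\rho^2+z^2)^{-1}$ on $\HH^n$, as a function of distance. The function $w=(\sinh\delta)^\rho g_z$ is a decaying solution of
$$w''=\big(z^2+\rho(\rho-1)\sinh^{-2}\delta\big)w.$$
The potential and all its derivatives decay exponentially. So the Liouville--Green expansion \cite[Chapter 10]{Olver} gives, for each $m$,
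\begin{equation}\label{wkb}
g_z(\delta)=c_z(\sinh\delta)^{-\rho}e^{-z\delta}\Big(\sum_{j<m}\alpha_j(\delta)z^{-j}+O(|z|^{-m})\Big),
\end{equation}
uniformly for $\delta\geq\ell_{\min}$ and $\re z\geq R$. Here $c_z\neq0$, $\alpha_0=1$, and the $\alpha_j$ are smooth and bounded.

Because $\Sigma$ has a collar, the volume of $\partial\tM$ inside a ball of radius $T$ is $O(e^{2\rho T})$. Hence
\begin{equation}\label{schur}
\sup_{v\in V,\ x\in H_v}\ \sum_{w\neq v}\int_{H_w}(\sinh d(x,y))^{-\rho}e^{-R\,d(x,y)}\,dy<\infty.
\end{equation}
Regard functions on $\Sigma$ as invariant functions on $\partial\tM$. For $\re z\geq R$ define a bounded operator on $L^2(\Sigma)$ by
$$K_zf(x)=\sum_{w\neq v}\int_{H_w}g_z(d(x,y))f(y)\,dy\qquad(x\in H_v).$$
The Green's function of $X$ is the sum of the $\Gamma$-translates of $g_z$. The term $w=v$, omitted from $K_z$, is the corresponding operator for $\HH^n/\Gamma_v$, which consists of two funnels. Therefore
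\begin{equation}\label{split}
\text{the compression of $G_z$ to $L^2(\Sigma)$ is }(2D_z)^{-1}+K_z.
\end{equation}
In particular
$$\ip{G_z\one}\one=\frac{\Vol(\Sigma)}{2D_z(0)}+\sum_{(v,w)}\int_{H_v}\int_{H_w}g_z(d(x,y))\,dy\,dx,$$
where the sum is over the oriented ortho geodesics. Each double integral depends only on $z$ and $\ell(v,w)$. By Theorem \ref{basmajian},
\begin{equation}\label{start}
\ip{G_z\one}\one\text{ is the same for $M$ and $M'$.}
\end{equation}

\subsection{Changing the boundary condition}
We now extend \eqref{start} from $N_z+D_z$ to the operators $N_z+D_zb$. These need not be invertible, so we work with Fredholm determinants \cite{Simon}.

Call a multiplier $b$ \textit{admissible} if $b(\mu)-1$ decays faster than every power of $\mu$. Each $\beta_t$ is admissible. For admissible $b$, the operator $D_z(b-1)$ is of trace class by Weyl's law. Let $\Pi f=\ip f\one\one$, and define
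\begin{align*}
Q_M(z;b)&=\det\big(1+G_zD_z(b-1)\big),\\
Q_M^+(z;b)&=\det\big(1+G_z(D_z(b-1)+\Pi)\big),\\
E(z;b)&=Q_M^+(z;b)\,Q_{M'}(z;b)-Q_{M'}^+(z;b)\,Q_M(z;b).
\end{align*}
These are holomorphic for $\re z\geq R$ and on $\CC\setminus Z$. When $N_z+D_zb$ is invertible, $Q_M\neq0$ and the formula for a rank one perturbation gives
\begin{equation}\label{ratio}
Q_M^+/Q_M=1+\Phi_M(z;b),\qquad \Phi_M(z;b):=\ip{(N_z+D_zb)^{-1}\one}\one.
\end{equation}
Let $\mathcal B$ be the set of admissible $b$ for which $E(\cdot\,;b)$ vanishes identically. By \eqref{start}, $1\in\mathcal B$. The next lemma is the key to the paper.

\begin{lem}\label{key}
If $b\in\mathcal B$ and $-t\notin C(\cS)$, then $b\beta_t\in\mathcal B$.
\end{lem}
\begin{proof}
Let $z\notin Z$ and $\beta=\beta_{\sin\pi z}$. By \eqref{reflection} and \eqref{resolvent}, for any trace class operator $B$,
$$\big(1+G_zD_z(\beta-1)\big)(1+G_{-z}B)=1+G_z\big(D_z(\beta-1)+B\big).$$
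Take $B=D_{-z}(b-1)$, and then $B=D_{-z}(b-1)+\Pi$. Since
$$D_z(\beta-1)+D_{-z}(b-1)=D_z(b\beta-1),$$
taking determinants gives
$$Q_M(z;b\beta)=Q_M(z;\beta)\,Q_M(-z;b),\qquad Q_M^+(z;b\beta)=Q_M(z;\beta)\,Q_M^+(-z;b).$$
The same holds for $M'$. By analytic continuation $E(-z;b)=0$, and so
\begin{equation}\label{diagonal}
E(z;b\beta_{\sin\pi z})=0\qquad(z\notin Z).
\end{equation}

Now fix $t$, outside the countable set $\sin(\pi Z)$. Choose $z_0$ with $\re z_0>R$ and $\sin\pi z_0=t$. By \eqref{diagonal}, the function $z\mapsto E(z;b\beta_t)$ vanishes at $z_0,z_0+2,z_0+4,\dots$.

We estimate this function on $\re z\geq R$. By Lemma \ref{continuation} and the bound on $D_z$, each determinant has the form $\det(1+T_z)$, where the singular values of $T_z$ are at most $|z|^3\epsilon_j$ for a fixed rapidly decreasing sequence $\epsilon_j$. Since $\log(1+x)\leq6x^{1/6}$,
$$\log|\det(1+T_z)|\leq\sum_j\log(1+|z|^3\epsilon_j)\leq6|z|^{1/2}\sum_j\epsilon_j^{1/6}.$$
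Hence $e^{-a\sqrt z}E(z;b\beta_t)$ is bounded on the half-plane for some $a>0$. The zeros $z_j$ of a non zero bounded holomorphic function on this half-plane satisfy the Blaschke condition $\sum(\re z_j-R)/|z_j|^2<\infty$. An arithmetic progression $z_0+2j$ does not. So $E(\cdot\,;b\beta_t)\equiv0$. The remaining values of $t$ follow by continuity.
\end{proof}

\begin{lem}\label{approx}
Let $b$ be a positive multiplier which equals $1$ outside a finite subset of $(\mu_*,\infty)$. Then $b$ is a uniform limit of elements of $\mathcal B$.
\end{lem}
\begin{proof}
Put $y=1/C$ where $C\neq0$, and $y=0$ where $C=0$. This is a bounded real multiplier. Let $p$ be odd and let $s\neq0$ be real and small. Then
$$\prod_{t^p=s}\beta_t^2=\Big(\frac{C^p-s}{C^p+s}\Big)^2=\Big(\frac{1-sy^p}{1+sy^p}\Big)^2,$$
also at points where $C=0$. By Lemma \ref{key}, all finite products of these multipliers lie in $\mathcal B$. With $s=-a/(4j)$, the $j$th power tends uniformly to $\exp(ay^p)$ as $j\to\infty$. Thus $\exp f(y)$ is in the uniform closure of $\mathcal B$ for every real odd polynomial $f$, and hence, by the Weierstrass theorem, for every real odd continuous $f$.

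On $\cS\cap(\mu_*,\infty)$ the function $y$ is injective, with values in $(0,1)$ which accumulate only at $0$. On the rest of $\cS$ we have $y=0$ or $|y|\geq1$. So we can choose $f$ with $f(y)=\log b$.
\end{proof}

\begin{prop}\label{moments}
Let $r_1,\dots,r_k$ be real multipliers which vanish for $\mu\leq\mu_*$ and tend to $0$ at infinity. For $\re z\geq R$ the sum over permutations
$$\sum_{\pi}\ip{K_zr_{\pi(1)}K_zr_{\pi(2)}\cdots K_zr_{\pi(k)}K_z\one}\one$$
is the same for $M$ and $M'$.
\end{prop}
\begin{proof}
By analyticity we may assume $z$ is real; we omit it from the notation. For $b$ uniformly close to $1$, the operator $N+Db$ is invertible and $\Phi_M(b)$ is continuous in $b$ for the uniform norm. By \eqref{ratio} and Lemma \ref{approx}, $\Phi_M(b)=\Phi_{M'}(b)$ whenever $B=D(b-1)$ is real, small and supported on a fixed finite subset of $(\mu_*,\infty)$.

For such $B$,
$$\Phi_M(b)=\ip{G\one}\one-\ip{GB(1+GB)^{-1}G\one}\one.$$
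As $B$ vanishes on $\CC^h$, we may replace $G$ by its compression \eqref{split}. Put $r=B(1+B/2D)^{-1}$. Then $1+GB=(1+Kr)(1+B/2D)$, so $B(1+GB)^{-1}=r(1+Kr)^{-1}$. Since $r\one=0$, we get
$$\Phi_M(b)=\ip{G\one}\one+\sum_{k\geq1}(-1)^k\ip{K(rK)^k\one}\one.$$
Here $r$ ranges over all small real multipliers supported on the given finite set. Comparing homogeneous terms and polarising proves the statement for finitely supported $r_i$. The general case follows by uniform approximation, because $K$ is bounded.
\end{proof}

\section{Recovering chains}\label{sec.moments}

\begin{prop}\label{matching}
Every chain of $M$ with positive steps matches a chain of $M'$.
\end{prop}

We will choose the multipliers in Proposition \ref{moments} so as to select the steps, and integrate in $z$ so as to select the total length. What remains in the limit is the Gaussian of Lemma \ref{gauss}.

\begin{proof}
Let the given chain have steps $e_1,\dots,e_k>0$ and total length $L$. Put $\nu=(k+1)(n-1)$, so that $\dim Y_c=2\nu$, and put $m=2\nu+1$.

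\textit{Step 1: selecting the steps.}
For real $\kappa\in C_c^\infty(0,\infty)$, consider the operator on $L^2(\Sigma)$ given by integration against $\kappa(d(x,y))$ on each wall. By Selberg's principle for point pair invariants, it is a multiplier $\hat\kappa$, given by the same function of $\mu$ for both manifolds, and it tends to $0$ at infinity. Let
$$P=\prod_{\mu\in\cS,\ \mu\leq\mu_*}\Big(\frac{d^2}{ds^2}+(n-2)\coth s\,\frac d{ds}+\mu\Big).$$
This is a monic differential operator, of order $2J$ say. Each factor is $\mu$ minus the radial Laplacian of $\HH^{n-1}$, so $\widehat{P\kappa}$ vanishes on $\cS\cap(-\infty,\mu_*]$.

Fix real $\varphi_1,\dots,\varphi_k\in C_c^\infty(\RR)$. For large $\lambda$ put
\begin{align*}
\kappa_i^\lambda(s)&=\lambda^{-J}P\big[\varphi_i(\sqrt\lambda\,(s-e_i))\big]\\
&=\varphi_i^{(2J)}(\sqrt\lambda\,(s-e_i))+O(\lambda^{-1/2}).
\end{align*}
This function is supported within $O(\lambda^{-1/2})$ of $e_i$, and its $j$th derivative is $O(\lambda^{j/2})$. Apply Proposition \ref{moments} to the corresponding multipliers and unfold the integrals. Since $\Gamma$ acts freely on chains, we find that
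\begin{equation}\label{unfold}
\sum_{c,\pi}\int_{Y_c}\prod_{j=0}^kg_z(\delta_j)\prod_{i=1}^k\kappa_i^\lambda(s_{\pi(i)})
\end{equation}
is the same for $M$ and $M'$. Here $c$ runs over the orbits of chains with $k$ steps, and $\pi$ over the permutations. By \eqref{wkb},
$$\prod_jg_z(\delta_j)=c_z^{k+1}e^{-zS}\Big(\sum_{j<m}A_jz^{-j}+O(A_0|z|^{-m})\Big),$$
where $A_0=\prod_j(\sinh\delta_j)^{-\rho}$, and the $A_j$ are smooth and $O(A_0)$. By \eqref{schur},
\begin{equation}\label{summable}
\sum_{c,\pi}\int_{Y_c}A_0e^{-RS}\prod_i|\kappa_i^\lambda(s_{\pi(i)})|=O(1)\qquad(\lambda\to\infty).
\end{equation}

\textit{Step 2: selecting the total length.}
Fix $F\in C_c^\infty(\RR)$ and put
$$f_\lambda(z)=\int F(\lambda(t-L))e^{zt}\,dt.$$
On the line $\re z=R$ this function decays rapidly, and its $L^1$ norm is bounded independently of $\lambda$. Fourier inversion gives
$$\frac1{2\pi i}\int_{\re z=R}f_\lambda(z)z^je^{-zS}\,dz=(-\lambda)^jF^{(j)}(\lambda(S-L)).$$
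Multiply \eqref{unfold} by $c_z^{-k-1}(-z/\lambda)^mf_\lambda(z)$ and integrate over this line. By \eqref{summable}, the expression
\begin{equation}\label{localised}
\sum_{c,\pi}\sum_{j<m}(-\lambda)^{-j}\int_{Y_c}A_j\,F^{(m-j)}(\lambda(S-L))\prod_i\kappa_i^\lambda(s_{\pi(i)})
\end{equation}
is the same for $M$ and $M'$, up to an error $O(\lambda^{-m})$.

On the support of the integrand $S\leq L+1$ and the $s_i$ are bounded. So $L(c)$ and the steps of $c$ are bounded. By Lemma \ref{finite}, only a fixed finite set of orbits contributes. We multiply \eqref{localised} by $\lambda^\nu$ and let $\lambda\to\infty$, treating each orbit separately.

If $L(c)>L$, the integrand vanishes for large $\lambda$.

If $L(c)<L$, then by Lemma \ref{gauss} the support lies in a fixed compact set on which $S$ has no critical point. Integrate by parts $m-j$ times along the vector field $\nabla S/|\nabla S|^2$. Each integration gains a factor $\lambda^{-1}$, and loses at most $\lambda^{1/2}$ from differentiating the $\kappa_i^\lambda(s_{\pi(i)})$. So each term is $O(\lambda^{-m/2})=o(\lambda^{-\nu})$.

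If $L(c)=L$, the support lies within $O(\lambda^{-1/2})$ of the minimum of $S$. The terms with $j\geq1$ are therefore $O(\lambda^{-\nu-1})$. The term with $j=0$ vanishes for large $\lambda$ unless $d_{\pi(i)}(c)=e_i$ for all $i$. In that case we rescale normal coordinates by $\sqrt\lambda$, and $\lambda^\nu$ times this term tends to
\begin{equation}\label{limit}
\prod_j(\sinh\ell_j)^{-\rho}\int_{\RR^{2\nu}}F^{(m)}(q_c(\eta))\prod_i\varphi_i^{(2J)}(\xi_{\pi(i)}(\eta))\,d\eta.
\end{equation}

Let $\mathcal C(M)$ be the finite set of pairs $(c,\pi)$ with $L(c)=L$ and $d_{\pi(i)}(c)=e_i$ for all $i$. We have shown that the sum of \eqref{limit} over $\mathcal C(M)$ equals the sum over $\mathcal C(M')$.

\textit{Step 3: separating the Gaussians.}
The restriction of $F^{(m)}$ to $[0,\infty)$ is an arbitrary smooth function of bounded support. By dominated convergence we may replace it by $e^{-t}$. By Lemma \ref{gauss}, \eqref{limit} then becomes a positive weight $w(c)$ times the integral of $\prod\varphi_i^{(2J)}$ against the centred Gaussian measure on $\RR^k$ with covariance
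$$\Xi^\pi(c)=(\Xi(c)_{\pi(i)\pi(j)})_{ij}.$$
The $\varphi_i$ are arbitrary, so the difference of the two sums of Gaussian measures is annihilated by $\partial_1^{2J}\cdots\partial_k^{2J}$. Taking Fourier transforms and dividing by $\prod\zeta_i^{2J}$, we get
$$\sum_{\mathcal C(M)}w(c)\,e^{-\zeta^T\Xi^\pi(c)\zeta/2}=\sum_{\mathcal C(M')}w(c)\,e^{-\zeta^T\Xi^\pi(c)\zeta/2}\qquad(\zeta\in\RR^k).$$
Exponentials of distinct quadratic forms are linearly independent, as one sees by restricting to a generic line. Since the weights are positive, every matrix which occurs on the left also occurs on the right. The given chain, with the identity permutation, belongs to $\mathcal C(M)$. This proves the proposition.
\end{proof}

\section{Rigidity in general}\label{sec.rigidity}

\subsection{Reconstructing the universal cover}

\begin{thm}\label{reconstruct}
Let $M,M'$ be finite disjoint unions of bordered manifolds with $\OO(M)=\OO(M')$. Then the universal cover of each component of $M$ is isometric to the universal cover of some component of $M'$.
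\end{thm}
\begin{proof}
Fix a component of $M$, with universal cover $\tM$ and set of normals $V$. Let $u,w_1,\dots,w_m$ be distinct elements of $V$ which span $\RR^{n,1}$, with $m$ odd. We first prove the following.

\medskip
\noindent\textsc{Claim.} There are a component of $M'$, with set of normals $V'$, and an element $\phi\in O(n,1)$ which sends $u,w_1,\dots,w_m$ into $V'$.
\medskip

For any other $x\in V$, let $c_x$ be the chain which runs twice through the list
$$u,x,w_1,\ u,x,w_2,\ \dots,\ u,x,w_m$$
and then ends with $u$. Any three consecutive terms are distinct, so its steps are positive. Its $6m$ lengths have the odd period $3m$, so those in even positions are a rearrangement of those in odd positions.

Four consecutive terms have one of the forms
$$(u,x,w_j,u),\qquad(x,w_j,u,x),\qquad(w_j,u,x,w_{j+1}),$$
with $j$ taken modulo $m$. By Lemma \ref{window}, $\cos\theta=1$ in the first two cases. In the third, $\cos\theta\neq0$ exactly when the components of $w_j$ and $w_{j+1}$ in $\mathrm{span}(u,x)^\perp$ are not orthogonal. Equivalently, the $3\times3$ matrix of products of $(u,x,w_j)$ with $(u,x,w_{j+1})$ has non zero determinant.

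This determinant is a polynomial in $x$, and it is not identically zero on $V$. Indeed, $\theta$ is the angle at $p(u,x)$ subtended by the feet $p(u,w_j)$ and $p(u,w_{j+1})$. It becomes acute when we move $p(u,x)$ far away by an element of $\Gamma_u$. By Lemma \ref{dense}, the set of $x\in V$ for which $c_x$ is good is therefore Zariski dense in $\mathcal Q$.

For each such $x$, Proposition \ref{matching} and Lemma \ref{decode} provide a chain of $M'$ with the same products between terms at most three places apart. By \eqref{closing}, all the terms corresponding to $u$ are equal to one vector $u'$, and all those corresponding to $x$ are equal to one vector $x'$. Let $w_1',\dots,w_m'$ be the terms corresponding to the first run through the $w_j$. Then
\begin{gather}
\ip{u'}{w_j'}=\ip u{w_j},\qquad\ip{w_j'}{w_{j+1}'}=\ip{w_j}{w_{j+1}}\quad(j<m),\label{fixed}\\
\ip{x'}{u'}=\ip xu,\qquad\ip{x'}{w_j'}=\ip x{w_j}.\label{moving}
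\end{gather}

The numbers in \eqref{fixed} do not depend on $x$. By Lemma \ref{finite} there are finitely many possibilities for the component of $M'$ and the orbit of $(u',w_1',\dots,w_m')$. Since $\mathcal Q$ is irreducible, one possibility occurs for a Zariski dense set $U\subset\mathcal Q$ of vectors $x$. After applying deck transformations, we may assume that the tuple $(u',w_1',\dots,w_m')$ itself is the same for all $x\in U$.

Define linear maps $\RR^{n,1}\to\RR^{m+1}$ by
\begin{align*}
Ty&=(\ip yu,\ip y{w_1},\dots,\ip y{w_m}),\\
T'y&=(\ip y{u'},\ip y{w_1'},\dots,\ip y{w_m'}).
\end{align*}
The map $T$ is injective, and $Tx=T'x'$ for $x\in U$ by \eqref{moving}. As $U$ spans, the image of $T'$ contains that of $T$. So $T'$ is injective with the same image, and $\phi=T'^{-1}T$ is a linear isomorphism with $\phi x=x'$ for $x\in U$.

The quadratic form $\ip{\phi y}{\phi y}-\ip yy$ vanishes on $U$, hence on $\mathcal Q$, and hence identically. Thus $\phi\in O(n,1)$. Finally,
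$$\ip{\phi y}{w_j'}=\ip y{w_j}=\ip{\phi y}{\phi w_j}\qquad\text{for all }y,$$
so $\phi w_j=w_j'$. Likewise $\phi u=u'$, and the claim is proved.

Now apply the claim to an increasing sequence of finite sets exhausting $V$, obtaining isometries $\phi_1,\phi_2,\dots$. After passing to a subsequence, they all use the same component of $M'$. By Lemma \ref{finite}, after composing with deck transformations and passing to a further subsequence, they agree on the first finite set. That set spans, so they are all equal to one isometry $\phi$, and $\phi(V)\subset V'$.

For distinct $v,w\in V$ the vector $v+w$ is timelike and future directed, because it pairs negatively with the interior points of $\tM$. The same holds in $V'$. So $\phi$ preserves $\HH^n$. If there were some $v'\in V'\setminus\phi(V)$, the open half-space beyond its wall would be disjoint from those beyond the walls of $\phi(V)$. It would then lie in $\phi(\tM)$, contradicting Lemma \ref{dense}. Therefore $\phi(V)=V'$, and $\phi$ is the required isometry.
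\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
If (1) holds, the universal covers are isometric by Theorem \ref{reconstruct}, and then the volumes are equal by Lemma \ref{covers}. The same lemma shows that (2) implies (1).

If (2) holds, identify the universal covers. Then $\Gamma$ and $\Gamma'$ are subgroups of the same finite index in $\hG$, so (3) holds for the orbifold $\tM/\hG$. Moreover, $\Gamma\cap\Gamma'$ gives a common finite cover. Clearly (3) implies (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{independent}]
The spectra are integer valued functions, so it suffices to rule out a non trivial relation with integer coefficients. Such a relation has coefficients of both signs. It therefore gives two disjoint unions with the same ortho spectrum, in which no component of one is commensurable with a component of the other. But Theorem \ref{reconstruct} provides two components with isometric universal covers, and these are commensurable by Lemma \ref{covers}.
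\end{proof}

\begin{proof}[Proof of Corollary \ref{list}]
By Theorem \ref{main}, the manifolds in question are the quotients $\tM/\Gamma'$ with $\Gamma'$ torsion free of index $d(M)$ in $\hG$. Two of them are isometric exactly when the subgroups are conjugate in $\hG$. Since $\hG$ is finitely generated, it has finitely many subgroups of this index.

For each $\gamma\in\Gamma$, some power $\gamma^j$ with $1\leq j\leq d(M)$ lies in $\Gamma'$. This gives the bound on the systole.

If $n=2$, the orientation preserving subgroup of $\hG$ is a finitely generated Fuchsian group which is neither elementary nor cocompact. It is a free product of cyclic groups with negative Euler characteristic, which is therefore at most $\frac12+\frac13-1=-\frac16$. Hence $\chi(\hG)\leq-\frac1{12}$, and $d(M)=\chi(M)/\chi(\hG)\leq12|\chi(M)|$.
\end{proof}

\begin{thebibliography}{DLMF}

\bibitem[Bas]{Bas} A. Basmajian, \textit{The orthogonal spectrum of a hyperbolic manifold}, Amer. J. Math. 115 (1993), 1139--1159.

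\bibitem[BS]{BS} L. Battista and J. Souto, \textit{Can you hear the shape of a hyperbolic surface? Now for real}, arXiv:2604.27990.

\bibitem[Bri]{Bri} M. Bridgeman, \textit{Orthospectra of geodesic laminations and dilogarithm identities on moduli space}, Geom. Topol. 15 (2011), 707--733.

\bibitem[BK]{BK} M. Bridgeman and J. Kahn, \textit{Hyperbolic volume of manifolds with geodesic boundary and orthospectra}, Geom. Funct. Anal. 20 (2010), 1210--1230.

\bibitem[Cal]{Cal} D. Calegari, \textit{Chimneys, leopard spots and the identities of Basmajian and Bridgeman}, Algebr. Geom. Topol. 10 (2010), 1857--1863.

\bibitem[Cha]{Cha} Y. Chaubet, \textit{Poincar\'e series for surfaces with boundary}, arXiv:2106.07604.

\bibitem[CG]{CG} S. S. Chen and L. Greenberg, \textit{Hyperbolic spaces}, in Contributions to Analysis, Academic Press, 1974, 49--87.

\bibitem[DN]{DN} T. Daud\'e and F. Nicoleau, \textit{Inverse scattering at fixed energy in de Sitter--Reissner--Nordstr\"om black holes}, arXiv:1004.1466.

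\bibitem[DLMF]{DLMF} \textit{NIST Digital Library of Mathematical Functions}, dlmf.nist.gov.

\bibitem[DV]{DV} S. Douba and F. Vargas Pallete, \textit{Bordered hyperbolic manifolds with a fixed perimeter-to-volume ratio}, arXiv:2607.05232.

\bibitem[GG]{GG} C. Guillarmou and L. Guillop\'e, \textit{The determinant of the Dirichlet-to-Neumann map for surfaces with boundary}, arXiv:math/0701727.

\bibitem[GZ]{GZ} L. Guillop\'e and M. Zworski, \textit{Upper bounds on the number of resonances for non-compact Riemann surfaces}, J. Funct. Anal. 129 (1995), 364--389.

\bibitem[LP]{LP} P. Lax and R. Phillips, \textit{Scattering theory for automorphic functions}, Princeton University Press, 1976.

\bibitem[LQ]{LQ} N. Le Quellec, \textit{Orthospectrum and simple orthospectrum rigidity: finiteness and genericity}, arXiv:2412.15034.

\bibitem[MM]{MM} H. Masai and G. McShane, \textit{On systoles and ortho spectrum rigidity}, Math. Ann. 385 (2023); arXiv:1909.09829.

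\bibitem[Olv]{Olver} F. W. J. Olver, \textit{Asymptotics and special functions}, Academic Press, 1974.

\bibitem[Ram]{Ramm} A. G. Ramm, \textit{An inverse scattering problem with part of the fixed-energy phase shifts}, Comm. Math. Phys. 207 (1999), 231--247.

\bibitem[Rei]{Reid} A. W. Reid, \textit{Traces, lengths, axes and commensurability}, Ann. Fac. Sci. Toulouse Math. 23 (2014), 1103--1118.

\bibitem[Sim]{Simon} B. Simon, \textit{Trace ideals and their applications}, 2nd ed., American Mathematical Society, 2005.

\bibitem[Sun]{Sun} T. Sunada, \textit{Riemannian coverings and isospectral manifolds}, Ann. of Math. 121 (1985), 169--186.

\bibitem[Vig]{Vig} M.-F. Vign\'eras, \textit{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. 112 (1980), 21--32.

\end{thebibliography}

\end{document}
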